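# Brownian motion of the Wulff droplet under Kawasaki dynamics at fixed temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Kawasaki dynamics for the two-dimensional Ising lattice gas on a torus of side $L$, at a fixed low temperature and a fixed density at which a droplet forms. We prove that on the time scale $L^4$ the droplet keeps its Wulff shape and its centre converges to Brownian motion. We identify the diffusion constant in terms of the conductivity of the pure phases. Earlier results required the temperature to tend to zero. We also prove Varadhan's decomposition of closed forms for the coexisting phases. No spectral gap or mixing-time estimate for the dynamics is used.

## 1. Introduction

### 1.1 Results

A configuration is a set $\eta$ of occupied sites of $\mathbb T_L=(\mathbb Z/L\mathbb Z)^2$ or of $\mathbb Z^2$, with indicator $\eta_x$. Let $\partial\eta$ be the set of dual edges separating occupied from vacant sites. Put
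$$z=e^{-\beta/2},\qquad w(\eta)=z^{|\partial\eta|}.$$
Let $N=\lfloor\rho L^2\rfloor$, and let $\mu=w/Z$ be the corresponding probability measure on the set $\Omega_N$ of $N$-particle configurations. This is the canonical Gibbs measure for the energy $-\sum_{x\sim y}\eta_x\eta_y$, as in [GL].

For a bond $b$, let $\eta^b$ be $\eta$ with the occupations at the ends of $b$ exchanged, and put $\nabla_bf(\eta)=f(\eta^b)-f(\eta)$. Kawasaki dynamics $\eta(t)$ has generator and Dirichlet form
$$\mathcal Lf=\sum_bc_b\nabla_bf,\qquad c_b(\eta)=1\wedge\frac{w(\eta^b)}{w(\eta)},\qquad \mathcal E(f)=\tfrac12\sum_b\mu\big(c_b(\nabla_bf)^2\big).$$

Let $\nu_\pm$ be the pure phases on $\mathbb Z^2$, with densities $\rho_\pm$. Put $\delta=\rho_+-\rho_-$ and $\lambda=(\rho-\rho_-)/\delta$. Let $W$ be the centred Wulff shape of area $\lambda$. It is strictly convex and has the symmetries of the square. For $\lambda<1/4$ it therefore fits in a square of side $0.71$, and we regard it as a subset of $\mathbb T^2=\mathbb R^2/\mathbb Z^2$. Define the droplet profile, the empirical measure and the centre by
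$$\varrho=\rho_-+\delta1_W,\qquad \pi(\eta)=L^{-2}\sum_{x\in\eta}\delta_{x/L},\qquad X_j(\eta)=\frac1{2\pi}\arg\sum_{x\in\eta}e^{2\pi ix_j/L},$$
with $\arg0=0$.

For $\nu=\nu_\pm$, a *form* is a pair $\omega=(\omega_1,\omega_2)$ in $L^2(\nu)$, with norm $\|\omega\|^2=\frac12\sum_i\nu(c_{0,e_i}\omega_i^2)$. For $b=\{x,x+e_i\}$ write $\omega_b=\tau_x\omega_i$, where $\tau_x$ is the shift. A form is *closed* if almost surely it sums to zero along every closed sequence of exchanges. Examples are
$$j^a_i=a_i(\eta_0-\eta_{e_i})\quad(a\in\mathbb R^2),\qquad (dg)_i=\nabla_{0,e_i}\sum_x\tau_xg\quad(g\text{ local}).$$
The Green–Kubo conductivity $\sigma=\sigma(\beta)$ is defined by
$$\sigma|a|^2=\inf_g\|j^a+dg\|^2.$$
By symmetry it is a scalar and is the same in both phases.

**Theorem 1.** *Let $\rho\in(0,1/4)$. There is $\beta_0$ such that for every fixed $\beta\ge\beta_0$ we have $\sigma>0$, and the following holds. Suppose that the law of $\eta(0)$ has a density with respect to $\mu$ bounded uniformly in $L$, and that $X(\eta(0))$ converges in law. Then, as $L\to\infty$,*
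$$\big(X(\eta(L^4t)),\ \pi(\eta(L^4t))\big)_{t\ge0}\ \Longrightarrow\ \big(\mathbf B_t,\ \varrho(y-\mathbf B_t)\,dy\big)_{t\ge0}$$
*in the Skorokhod topology. Here $\mathbf B$ is Brownian motion on $\mathbb T^2$ with generator $\mathsf D\Delta$, where*
$$\mathsf D=\frac{2\sigma}{(\rho-\rho_-)(\rho_+-\rho)}.$$
*Moreover, $\sigma=(1+o(1))e^{-2\beta}$ as $\beta\to\infty$.*

**Theorem 2.** *For large $\beta$ and $\nu=\nu_\pm$, every closed form lies in $j^a+\overline{\{dg:g\text{ local}\}}$ for a unique $a\in\mathbb R^2$.*

### 1.2 Previous results

Beltrán and Landim [BL] described tunnelling between square ground states as $\beta\to\infty$ on a fixed torus. Gois and Landim [GL] obtained Brownian motion of an $n\times n$ square when $L$ grows with $\beta$. Their hypotheses include $Le^{-\beta}\to0$, and in their regime the system is almost always in an exact ground state. Kim [Ki] treated strip-shaped ground states, again as $\beta\to\infty$.

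At fixed temperature the interface is rough and both phases contain a positive density of excitations. We know of no earlier theorem on the motion of the droplet in this regime. A diffusion constant inversely proportional to the area is the physical prediction for transport through the bulk [KBE]. For comparison, the motion of a droplet under Glauber dynamics is known at zero temperature [LST], while polynomial mixing with plus boundary conditions at fixed low temperature was proved only recently [GG].

Gois and Landim did not determine their time scale $\theta_\beta$, the inverse mean-square displacement per unit time. They expected its order to lie between $ne^{2\beta}$ and $n^2e^{2\beta}$. When $L\to\infty$ first and $N=n^2$, Theorem 1 gives for the corresponding quantity
$$\frac{L^2}{4\mathsf D}\sim\frac{1-\rho}{8}\,n^2e^{2\beta}.$$

The decomposition of closed forms is due to Varadhan [V]. It was extended to Gibbs measures under mixing conditions in [VY], and to general interactions with product measures in [BS]. Those proofs use a diffusive spectral gap, which is not available at coexistence. Lower bounds on the conductivity go back to [SY].

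We do not treat temperatures near the critical point, the strip regime, or initial states far from equilibrium.

Apart from textbook facts, our only input is the static Wulff theorem of Dobrushin, Kotecký and Shlosman [DKS]. We use the following consequence of its formulation in [Sh, §3.2].

**Theorem A.** *Let $0<\lambda<1/4$ and let $\beta$ be large. With $\mu$-probability tending to one, one connected component of $\partial\eta$ lies within Hausdorff distance $L^{3/4}(\log L)^C$ of a translate of $L\,\partial W$ and encloses area $\lambda L^2+O(L^{6/5}(\log L)^C)$. All other components have length $O(\log L)$.*

### 1.3 Method

We prove convergence of Dirichlet forms, in the spirit of Mosco [Mo]. A function $f$ with $\mathcal E(f)=O(L^{-4})$ responds to the displacement of one particle like a potential with some gradient $L^{-3}a(y)$. By Theorem 2, its rescaled energy is at least $\sigma\int|a|^2$.

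The main step is the *force balance*
$$\nabla\bar f=\delta\int_Wa,$$
where $\bar f$ is the limiting mean of $f$ given the centre. Minimizing the energy under this constraint gives $\mathsf D$.

To prove the force balance, we translate the interface by one lattice step. We do this with two kinks that climb its two sides at nearly equal heights. The partly translated interface is almost in equilibrium (Lemma 7). This fact replaces any estimate on the relaxation of the interface.

## 2. Tools

### 2.1 Conventions

Lattice distances are graph distances, and $B(x,s)$ is a ball. Constants $c,C$ may depend on $\beta$ and $\rho$, whereas $C_0$ denotes an absolute constant. Set
$$\ell_0=\lceil\varepsilon_0\log L\rceil,\qquad\ell=\lceil\log^2L\rceil.$$
We write $a\lesssim b$ for $a\le\ell^CC_0^{\ell_0}b$. We fix $\varepsilon_0$ so small that each of the finitely many such factors below is $O(L^{0.001})$. We then take $\beta$ large.

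A quantity is *negligible* if it is $O(L^{-\alpha(\beta)})$ with $\alpha(\beta)\to\infty$. It stays negligible after multiplication by a fixed power of $L$, and we often omit negligible terms. For probability measures, $P\simeq Q$ means that $P(E)=(1+o(1))Q(E)$ up to a negligible error, uniformly in the event $E$.

A site is *free* if both its coordinates are even and its eight surrounding sites are vacant. On the torus we use the even coordinates in $[0,L-2]$. Under the weight $w$, given everything else, free sites are occupied independently with probability $p=z^4/(1+z^4)$. We use them as a reservoir of particles.

### 2.2 Contour gases

A *contour* is a connected set of dual edges with all degrees even. It is *short* if it has at most $\ell$ edges, and *long* otherwise. Interiors, written $\operatorname{Int}$, are taken mod 2.

The *gas* of a finite family of contours is the random union $S$ of vertex-disjoint members, with weight $z^{|S|}$. The measure $\nu_-$ is the limit law of $\operatorname{Int}S$ for the gas of all contours in a growing box.

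For independent gases $S,S'$, call the components of $S\cup S'$ *clusters*. We use three elementary facts.

* **Peierls bound.** Given contours are all present with probability at most $z^{\text{total length}}$. So the cluster of a given vertex has at least $s$ edges with probability at most $(C_0z)^s$. In particular, clusters with more than $c\ell_0$ edges are negligible, for any absolute $c>0$.
* **Swapping** (as in [vdB]). Choose clusters as a function of $S\cup S'$, such that each contour contained in them belongs to both families or to neither. Exchanging $S$ and $S'$ on these clusters is a weight-preserving involution. It therefore preserves the joint law.
* **Erasing.** If $\gamma\subset\partial\eta$ is a union of contours, flip the sites of $\operatorname{Int}\gamma$ in lexicographic order. Every intermediate configuration has weight at least $w(\eta)$. Indeed, removing the first site of a finite set does not increase its perimeter.

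**Lemma 3.** *Let $Q$ be a set of $O(L^2)$ vertices.*

(a) *Suppose two families agree on contours with at most $\ell_0$ edges lying within distance $\ell_0$ of $Q$. Then the contours meeting $Q$ have the same law in both gases, up to negligible total variation.*

(b) *The contours meeting $Q$, and those meeting a set at distance more than $\ell_0$ from $Q$, are independent up to negligible total variation.*

(c) *In a gas of short contours, let $Y=\sum_{x\in Q}Y_x$, where $|Y_x|\le1$ depends on the contours within distance $5\ell$ of $x$. Then*
$$P(|Y-EY|>t)\le2\exp\big(-t^2/(|Q|\ell^C)\big).$$

(d) *Let $\Xi(G)$ be the partition function of the short contours avoiding a vertex set $G$. Adding a vertex to $G$ multiplies $\Xi(G)$ by a number in $[1/2,1]$. If $G$ fits in a square of side $0.9L$, then up to a negligible error*
$$\log\frac{\Xi(G)}{\Xi(\emptyset)}=\sum_{v\in G}\psi\big((G-v)\cap B(0,\ell_0)\big),$$
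*for a function $|\psi|\le1$ that does not depend on $G$.*

*Proof.* For (a) and (b), take two independent gases and swap the clusters that meet $Q$ and have at most $\ell_0$ edges.

For (c), reveal the contour through each vertex near $Q$ in turn. At each stage the unrevealed contours form a gas. Two outcomes of one step give families that differ only in contours meeting a set of $O(\ell)$ vertices. Swapping all clusters that avoid this set couples the two conditional laws, with mean change in $Y$ at most $\ell^C$. Now apply Azuma's inequality.

The ratio in (d) is the probability that no contour passes through the new vertex. Add the vertices of $G$ in lexicographic order and use (a). ∎

By (a), these statements apply to $\nu_-$ in regions of diameter $O(L)$, with negligible errors.

### 2.3 The potential of an added particle

Let $h_\zeta(x)$ be the vacant site of $\zeta$ nearest to $x$, with a translation-covariant rule for ties. Put $\kappa_\zeta(x)=1+|h_\zeta(x)-x|$. For $f$ on $\Omega_N$ and $\zeta\in\Omega_{N-1}$, define
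$$u_\zeta(x)=f(\zeta\cup h_\zeta(x)),\qquad\nabla_iu(x)=u(x+e_i)-u(x),\qquad\mathfrak e_\zeta(x)=\kappa_\zeta(x)^{-10}\sum_i(\nabla_iu_\zeta(x))^2.$$

**Lemma 4.** $\ Z^{-1}\sum_{\zeta\in\Omega_{N-1}}w(\zeta)\sum_x\mathfrak e_\zeta(x)\le C\mathcal E(f)$.

*Proof.* Let $k=\kappa_\zeta(x)$. Join $h_\zeta(x)$ to $h_\zeta(x+e_i)$ by a shortest path, chosen covariantly. It has at most $2k$ bonds. Move the added particle from each vacancy $y$ of $\zeta$ on this path to the next one, $y'$, by moving the hole at $y'$ back to $y$.

Each bond $b$ of the path is used once. The configuration at that moment is $(\zeta\cup\{y,y'\})\setminus\{v\}$ with $v\in b$, and its weight is at least $cw(\zeta)$. Given this configuration, $b$ and $k$, there are at most $Ck^6$ choices of $(x,y,y',v)$, and these determine $\zeta$. The claim follows from Cauchy–Schwarz, since $\sum_kk^{-10}\cdot k\cdot k^6<\infty$. ∎

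Effective resistances in a square, or in the torus, are $O(\log L)$. So for such a set $B$,
$$(\operatorname{osc}_Bu)^2\le C\log L\sum_{x\in B}\sum_i(\nabla_iu(x))^2.\tag{2.1}$$

## 3. Closed forms in the pure phases

Let $\omega$ be closed. For almost every $\eta$ there is a function $F$ on the finite rearrangements of $\eta$, unique up to a constant, with $\nabla_bF=\omega_b$. Using $F$ in place of $f$ defines the increments of $u_\zeta$. The proof of Lemma 4 gives $\nu(\mathfrak e(0))\le C\|\omega\|^2$. Since $\kappa$ has exponential tails, the *slope*
$$a_i(\omega)=\nu(\nabla_iu(0))$$
satisfies $|a(\omega)|\le C\|\omega\|$.

For $\omega=j^a+dg$, the field $u(x)-a\cdot x$ is stationary and integrable after a choice of additive constant. So the slope is $a$. This proves $\sigma>0$ and the uniqueness in Theorem 2. It also shows that Theorem 2 implies
$$\|\omega\|^2\ge\sigma|a(\omega)|^2\quad\text{for every closed }\omega.\tag{3.1}$$

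**Proof of Theorem 2.** By particle–hole symmetry take $\nu=\nu_-$. Subtracting some $j^a$, assume that $a(\omega)=0$. In this proof $L$ is a free parameter. We let $L\to\infty$ first, and then a second parameter $m\to\infty$.

*Step 1: a bounded function that changes little under flips.* Let $\Lambda=[-3L,3L]^2$, and let $R$ be the set of free sites of $\xi$ in $\Lambda+8Le_1$. Put $q(\xi)=|\xi\cap\Lambda|-\lfloor\rho_-|\Lambda|\rfloor$, and
$$\mathcal T=\{|R|\ge cL^2,\ |q|\le3mL\}.$$
For small $c$, the first condition fails with negligible probability.

On $\mathcal T$, form $\hat\xi$ by replacing $\xi\cap R$ with a uniform subset of $R$ of size $\lfloor p|R|\rfloor+J-q(\xi)$, where $J$ is uniform on $\{1,\dots,L\}$. Form $\check\xi$ in the same way with one particle fewer. By Stirling's formula, the laws of $\hat\xi$ and $\check\xi$, for $\xi\sim\nu$ restricted to $\mathcal T$, are at most $C_m\nu$.

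If two configurations agree outside $\Lambda$, their hatted versions with the same $J$ are rearrangements of each other. So $\hat F(\xi)=E[F(\hat\xi)\mid\xi]$ is defined up to a constant depending on $\xi\setminus\Lambda$, and this constant will play no role. For vacant $x\in\Lambda$,
$$\hat F(\xi\cup x)-\hat F(\xi)=E[u_{\check\xi}(x)-u_{\check\xi}(Y)\mid\xi],$$
where $Y$ is uniform in $R\setminus\check\xi$.

Let $\mathcal H$ be the event that, in $[-12L,12L]^2$, we have $\kappa\le\ell$ everywhere and $\sum\kappa^{10}\le CL$ along every row and column. Its complement is negligible. These bounds pass to $\check\xi$ up to constants, because $\kappa_{\check\xi}\le\kappa_\xi+1$.

Under these bounds, Cauchy–Schwarz along a row and a column gives
$$L^{-2}|u(x)-u(y)|^2\le CL^{-1}\sum_{v\in\text{path}}\mathfrak e(v).$$
The right side is uniformly integrable under $\nu$. The left side tends to zero in probability, uniformly in $x,y$, by the ergodic theorem and $a(\omega)=0$. Also, on a square $B$ of side $\asymp L^{1/4}$, (2.1) bounds the mean squared oscillation of $u$ on this event by $\ell^CL^{1/2}$. Hence, uniformly over such $B\subset\Lambda$,
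$$\nu\Big[1_{\mathcal T\cap\mathcal H}\max_{x\in B\setminus\xi}|\hat F(\xi\cup x)-\hat F(\xi)|^2\Big]=o(L^2).\tag{3.2}$$

With $\chi(t)=1\wedge(2-|t|)_+$, define
$$G(\xi)=1_{\{|R|\ge cL^2\}}\,\chi\big(q(\xi)/mL\big)\exp\big(i\hat F(\xi)/L^2\big).$$
Then
$$|G(\xi\cup x)-G(\xi)|\le(mL)^{-1}+L^{-2}1_{\mathcal T}|\hat F(\xi\cup x)-\hat F(\xi)|.\tag{3.3}$$

*Step 2: erasing a cluster.* Let $\xi,\xi'$ be independent with law $\nu$. Add to $\partial\xi\cup\partial\xi'$ the edges of the two unit squares centred at the ends of $b$. Let $\mathcal K_b$ be the component containing them, and $s_b$ its number of edges. Let $\xi^{[b]}$ be $\xi$ with its contours in $\mathcal K_b$ erased. We claim that
$$\Sigma:=\sum_{b\subset[-2L-3,2L+3]^2}E\big[s_b^31_{s_b\le\ell_0}|G(\xi)-G(\xi^{[b]})|^2\big]\le Cm^{-2}+o(1).\tag{3.4}$$

Erasing uses at most $s_b^2$ flips. So Cauchy–Schwarz gives
$$\Sigma\le\sum_{x\in\Lambda}\nu\big[I_x(\xi)\,|G(\xi\cup x)-G(\xi)|^2\big].$$
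Here $I_x\,d\nu$ is the expected number of bonds $b$ of $\mathbb Z^2$, counted with weight $s_b^51_{s_b\le\ell_0}$, whose erasing path contains the flip between $\xi$ and $\xi\cup x$.

The $I_x$ are translates of one local function of range $O(\ell_0)$. Its mean is at most $2Es_b^7\le C$. Since erasing never takes the weight below its initial value, $I_x\lesssim1$. By Lemma 3(c), outside a negligible event, $\sum_{x\in B}I_x\le C|B|$ for every square $B\subset\Lambda$ of side $\asymp L^{1/4}$. Now (3.2), (3.3) and $|G|\le1$ give (3.4).

*Step 3: the local function.* For $j\in[L,2L]$ put $\Lambda_j=[-j,j]^2$. Say that $\mathcal K_b$ *crosses* if it meets the boundary of this square. This happens for at most $s_b$ values of $j$. So we can fix $j$ with
$$\sum_bE\big[s_b^21_{s_b\le\ell_0}1_{\mathcal K_b\text{ crosses}}|G(\xi)-G(\xi^{[b]})|^2\big]\le\Sigma/L,\tag{3.5}$$
where $b$ ranges as in (3.4).

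Let $\eta,\eta'$ be independent with law $\nu$. Let $\xi$ have the contours of $\eta$ on the clusters inside $\Lambda_j$, and those of $\eta'$ on all other clusters. Let $\xi'$ make the opposite choices. By swapping, $(\xi,\xi')$ has law $\nu\otimes\nu$. Set
$$g(\eta)=\frac{L^2}{|\Lambda_j|}\,E_{\eta'}\operatorname{Im}\big[G(\xi)\overline{G(\eta')}\big].$$
This depends only on the sites in $\Lambda_{j+2}$.

Condition on everything except which replica carries which contours on each inside cluster. These assignments are independent fair coins, and $\xi$ and $\eta'$ correspond to opposite assignments. Changing one coin amounts to erasing a cluster and regrowing it. The Efron–Stein inequality therefore gives $E|G(\xi)-G(\eta')|^2\le C\Sigma+o(1)$. Since $\nu(q^2)\le CL^2$,
$$E\big|1-G(\xi)\overline{G(\eta')}\big|^2\le Cm^{-2}+o(1).\tag{3.6}$$

By translation invariance, $dg\to\omega$ will follow if the average over $b\subset\Lambda_{j+3}$ of
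$$\Big\|L^2\nabla_b\operatorname{Im}\big[G(\xi)\overline{G(\eta')}\big]-\omega_b(\eta)\Big\|_{L^2(\nu\otimes\nu)}\tag{3.7}$$
tends to zero. Here $\nabla_b$ acts on $\eta$. The event $s_b>\ell_0$ is negligible, and $\mathcal K_b$ is unchanged by $\eta\mapsto\eta^b$. If $\mathcal K_b$ lies outside $\Lambda_j$, the gradient vanishes. Two cases remain.

Suppose $\mathcal K_b$ crosses. The two values of $\xi$ give the same $\xi^{[b]}$, and the law of $\eta^b$ is at most $C\nu$. Also $d_b:=1+\operatorname{dist}(b,\partial\Lambda_j)\le Cs_b$, and $\sum_bd_b^{-2}\le CL$. By Cauchy–Schwarz and (3.5), the gradients in this case contribute at most $C\Sigma^{1/2}$ to the average.

Suppose $\mathcal K_b$ lies inside $\Lambda_j$. Then $\xi$ changes to $\xi^b$, and the gradient term in (3.7) equals
$$\operatorname{Im}\big[G(\xi)\overline{G(\eta')}\,L^2(e^{i\hat\omega_b/L^2}-1)\big],\qquad\hat\omega_b=E[\omega_b(\hat\xi)\mid\xi].$$
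Its $L^2$ norm is at most $C_m$. So bonds within distance $3\ell$ of the boundary contribute $o(1)$ to the average.

For the other bonds, $\hat\xi$ agrees with $\eta$ within distance $\ell$ of $b$, outside a negligible event. Approximate $\omega$ by bounded local functions and use the domination of the law of $\hat\xi$. This gives $1_{\mathcal T}(\hat\omega_b-\omega_b(\eta))\to0$ in $L^2$, uniformly in $b$. Thus (3.7) is at most
$$o(1)+\big\|(1-G(\xi)\overline{G(\eta')})\,\omega_b(\eta)\big\|_2.$$
By (3.6) and the integrability of $\omega_i^2$, this vanishes as $L\to\infty$ and then $m\to\infty$. ∎

## 4. The canonical measure near the droplet

### 4.1 Conditioning away from the interface

For $V\subset\mathbb T_L$, let $P_V$ be the law of $\eta=V\triangle\operatorname{Int}S$, where $S$ is the gas of short contours avoiding $\partial V$. Write $\Xi_V$ for its partition function and $\bar n_V=P_V|\eta|$ for its mean particle number. Let $\mu_V$ and $\mu_V'$ be $P_V$ conditioned on $|\eta|=N$ and on $|\eta|=N-1$ respectively.

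Call $V$ *admissible* if $|\partial V|\le L\log L$ and $\big||V|-\lambda L^2\big|\le L^{1.201}$. A *layer* for $V$ is a set $A$ of at most $L\ell^C$ sites that contains all sites within distance $\ell^2$ of $\partial V$. Given a layer, we use the following terms.

* The *reservoir* $R$ is the set of free sites whose $3\times3$ block misses $A$.
* A contour of $S$ is *near* if its interior lies in $A$.
* The *far data* $\vartheta$ are the other contours of $S$, except the unit squares around sites of $R$.

Put $\xi=\eta\setminus R$. The far data determine $R$ and $\xi\setminus A$. Under $P_V$, given $\vartheta$, the near contours form a gas, which gives $\xi$ a law $P_V^\vartheta$. The reservoir is independently Bernoulli$(p)$. Conditioning on $|\eta|=N$ makes the reservoir uniform given its particle number, and reweights $(\vartheta,\xi)$ by
$$\mathsf b(|\xi|),\qquad\mathsf b(n)=P\big(\operatorname{Bin}(|R|,p)=N-n\big).$$

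Put $r=L^{0.9}$. Call $\vartheta$ *good* if every ball of radius $r$ contains at least $cr^2$ reservoir sites and
$$\big|N-|\xi\setminus A|-p|R|\big|\le L^{1.21}.$$

An admissible $V'$ is a *neighbour* of $V$ if $A$ is a layer for both, $V\triangle V'$ lies within distance 2 of $\partial V$, and $|\bar n_{V'}-\bar n_V|\le CL^{0.77}$. Define a law $Q_{V,V'}$ as follows: sample a good $\vartheta$ from $\mu_V$, sample $\xi$ from $P_{V'}^\vartheta$, and fill the reservoir uniformly to a total of $N-1$ particles.

**Lemma 5.** *Let $V$ be admissible, $V'$ a neighbour of $V$, and $N'\in\{N-1,N\}$.*

(a) *$P_V(|\eta|=N')\ge\exp(-L^{0.41})$, and bad $\vartheta$ are negligible under $\mu_V$ and $\mu'_V$.*

(b) *$P_{V'}(|\eta|=N')=(1+o(1))P_V(|\eta|=N)$, and $Q_{V,V'}\simeq\mu'_{V'}$.*

(c) *If $V'=V+e_1$ and $\vartheta$ is good, then $\mu_{V'}(\vartheta)=(1+O(L^{-1.1}))\mu_V(\vartheta)$.*

(d) *For good $\vartheta$, the density of $\xi$ under $\mu_V(\cdot\mid\vartheta)$ with respect to $P_V^\vartheta$ is $1+O(L^{-0.28})$, outside a set negligible for both measures. The same holds for $\mu_V'$.*

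(e) *On the union of any two balls of radius $\ell$, the marginals satisfy $\mu_V\simeq P_V\simeq\mu_V'$. Under $\mu_V'$, the twentieth moment of $\kappa(x)$ is bounded and the event $\{\max\kappa>\ell\}$ is negligible.*

*Proof.* (a) By Lemma 3(a), $\bar n_V=N+O(L^{1.201})$. By Lemma 3(c), with probability at least $1/2$ we have $|R|\ge cL^2$ and $|\xi|+p|R|=N+O(L^{1.201})$. On this event $\mathsf b\ge\exp(-CL^{0.402})$, which gives the lower bound. The first condition for goodness fails with $P_V$-probability at most $\exp(-r^2/\ell^C)$. If the second fails, then $\mathsf b\le\exp(-cL^{0.42})$. This proves (a).

The remaining parts rest on three observations.

First, $P_V(\vartheta)=z^{|\vartheta|}(1+z^4)^{|R|}\,\Xi_V^\vartheta/\Xi_V$, where $\Xi_V^\vartheta$ is the partition function of the near gas. Remove the constraints at the vertices of $\partial V$ one at a time and use Lemma 3(a). This shows that $\Xi_V^\vartheta/\Xi_V$ is independent of those constraints up to negligible relative error. Hence $P_{V'}(\vartheta)/P_V(\vartheta)-1$ is negligible.

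Second, for $k=1,2,3$, the $k$th cumulants satisfy
$$\operatorname{cum}_k^{P_{V'}^\vartheta}|\xi|-\operatorname{cum}_k^{P_V^\vartheta}|\xi|=\operatorname{cum}_k^{P_{V'}}|\eta|-\operatorname{cum}_k^{P_V}|\eta|\tag{4.1}$$
up to a negligible error. To see this, expand into joint cumulants of $k$ occupation variables. Tuples of diameter greater than $10\ell$ are negligible by Lemma 3(b). Any other tuple is either far from $\partial V$ or far from $A^c$. By Lemma 3(a), in the first case it contributes to neither side, and in the second it contributes equally to both.

Third, let $\vartheta$ be good, and extend $\mathsf b$ to real arguments by the Gamma function. Throughout the range of $|\xi|$ we have $(\log\mathsf b)'=O(L^{-0.79})$, and $(\log\mathsf b)^{(k)}=O(L^{2-2k})$ for $k=2,3,4$. So
$$|\mathsf b^{(k)}|\le CL^{-0.79k}\,\mathsf b\qquad(k\le4).\tag{4.2}$$
By Lemma 3(c), $|\xi|$ is sub-Gaussian with variance parameter $L\ell^C$ under both $P_V^\vartheta$ and $P^\vartheta_{V'}$.

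Part (d) follows by restricting to deviations of $|\xi|$ of at most $L^{0.51}$.

For (b), the means of $|\xi|$ under the two laws differ by $O(L^{0.77})$, by (4.1). Call $\xi$ *typical* if $\big||\xi|-P_V^\vartheta|\xi|\big|\le L^{0.78}$. Atypical $\xi$ are negligible, with or without the weight $\mathsf b$. On typical $\xi$, the weight $\mathsf b$ is constant up to a factor $1+o(1)$. Summing over good $\vartheta$ gives the first claim. The second follows from the identity, valid up to negligible normalization,
$$Q_{V,V'}(\zeta)=\frac{P_V(\vartheta)}{P_{V'}(\vartheta)}\cdot\frac{P_V^\vartheta(\mathsf b)}{\mathsf b(|\xi|+1)}\cdot\frac{P_{V'}(\zeta)}{P_V(|\eta|=N)}.\tag{4.3}$$

For (c), the right side of (4.1) vanishes by translation invariance, and $P_{V'}(|\eta|=N)=P_V(|\eta|=N)$. Expand $\mathsf b$ to third order about the mean of $|\xi|$. By (4.2),
$$P_{V'}^\vartheta(\mathsf b)/P_V^\vartheta(\mathsf b)=1+O(L^{-3.16}L^2\ell^C).$$

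For (e), enlarge $A$ by the $\ell^2$-neighbourhoods of the two balls, and use (d) and Lemma 3(a). Finally, $P_V(\kappa(x)>s)\le Ce^{-cs}$, because isolated holes can be inserted independently into a full ball. ∎

### 4.2 Regularity of the long contour

Put $K=\lfloor L^{0.76}\rfloor$. Let $\Gamma$ be a long contour that fits in a square of side $0.9L$, and put $V=\operatorname{Int}\Gamma$. Let $\mathbf c(\Gamma)$ be the centre of its bounding box, rounded down to a lattice site. Set
$$\mu[\Gamma]=Z^{-1}z^{|\Gamma|}\,\Xi_V\,P_V(|\eta|=N).$$
This is the probability that $\Gamma$ is the only long contour and encloses the dense phase. Call $\Gamma$ *good* if it has the following properties.

* **(G1)** $|\Gamma|\le CL$, $\big||V|-\lambda L^2\big|\le L^{1.2}\ell^C$, and $\Gamma$ is within Hausdorff distance $K$ of $\mathbf c(\Gamma)+L\,\partial W$.
* **(G2)** Every trail in $\Gamma$ with $k\in[\ell_0,L^{0.6}]$ edges has endpoints at distance at least $0.99k$.
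* **(G3)** On every Euler tour of $\Gamma$, two points at distance $d\le L^{0.78}$ are joined by an arc of at most $\max(2d,\ell_0)$ steps.

By (G1) and (G3), a good contour has $O(s)$ vertices in any ball of radius $s\ge\ell_0$.

**Lemma 6.** $\sum_{\Gamma\text{ good}}\mu[\Gamma]\to1$.

*Proof.* (G1). Apply Lemmas 5(a) and 3(d) to a square $V$ of the right area. This gives $Z\ge e^{-CL}\Xi(\emptyset)$. The configurations whose only long contour is $\Gamma$ have total weight at most $2z^{|\Gamma|}\Xi(\emptyset)$. This gives the length bound. Those with the dense phase outside $\Gamma$ carry a further factor $\exp(-L^2/\ell^C)$, by Lemma 3(c). The rest is Theorem A.

(G2). By Lemma 5(a), we may assume that $\eta$ has at least $cL^2$ free sites, of which a fraction $p+O(L^{-0.79})$ is occupied. Suppose a trail $\gamma$ of length $k$ violates (G2). Close it by a shortest path, and flip the interior $U$ of the resulting loop. This map is injective and shortens $\partial\eta$ by at least $0.01k$.

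Since $|U|\le k^2\le L^{1.2}$, the estimates on free sites persist. So restoring the particle number on the free sites changes the total weight by a factor at most $\exp(Ck^2L^{-0.79})\le e^k$, as in (4.2). Summing over $\gamma$ and over the change in particle number gives $L^2\sum_{k\ge\ell_0}(C_0z^{0.01})^k$, which is negligible.

(G3). Given (G2), it suffices to exclude two points at distance $d\le L^{0.78}$ for which both arcs are longer than $\max(2d,L^{0.6})$. Close both arcs by the same shortest path $\gamma'$. Both loops lie in a tube of width $CL^{0.78}$ about the Wulff curve, and their interiors sum to $V$ mod 2. So one of the interiors, $U$, lies in the tube. Let its arc be $\gamma$, of length $k$. Then $V_1=V\triangle U$ satisfies
$$|\partial V_1|\le|\Gamma|-k/2,\qquad|U|\le C\min(k^2,L^{1.78})\le CkL^{0.89}.$$

We now repair the area. Put $m=\lceil kL^{-0.1}\rceil$. Each of the $cL$ central rows contains at least $cL$ sites of $V_1$. By averaging, one of these rows meets at most $C$ edges of $\partial V_1$, and has at most $Cm$ such edges in the band of half-height $2m$ around it. Repeat this row at most $m$ times, or delete at most $m$ rows there. We obtain $V_2$ with $\big||V_2|-|V|\big|\le L$. This set is admissible, and by Lemma 3(d),
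$$|\partial V_2|\le|\Gamma|-k/2+Cm,\qquad\Xi_V\le2^ke^{Cm}\,\Xi_{V_2}.$$

Record $\gamma$, the row operation, and the edges of $\partial V_1$ in the band. Every component of $\partial V_1$ meets $\gamma\cup\gamma'$. So every component of $\partial V_2$ meets a set of at most $C_0k$ vertices determined by the record. Record also which of these vertices lie on $\partial V_2$. There are at most $C_0^kL^{Cm}$ records.

Given the record, any configuration in the support of $P_{V_2}$ determines $V_2$, and hence $\Gamma$. So for each record, the sum over $\Gamma$ of $z^{|\partial V_2|}\Xi_{V_2}P_{V_2}(|\eta|=N)$ is at most $Z$. By Lemma 5(a), the excluded contours have total mass at most
$$\sum_{k\ge L^{0.6}}C_0^kL^{Cm}z^{k/2-Cm}\exp(L^{0.41}),$$
which is negligible. ∎

Define $\mu^\circ=\sum_{\Gamma\text{ good}}\mu[\Gamma]\,\mu_V'$. By Lemma 5(b), for every $\Gamma$ with admissible interior,
$$\mu[\Gamma]\,\mu_V'=(1+o(1))\,w/Z\quad\text{on the support of }\mu_V'.\tag{4.4}$$

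Lemmas 5(e) and 3(a,b) give a law of large numbers for spatial averages of local functions, under both $\mu$ and $\mu^\circ$. Since $\int_W\cos(2\pi y_j)\,dy>0$, it follows that in probability
$$X-\mathbf c(\Gamma)/L\to0,\qquad\pi-\varrho(y-X)\,dy\to0.\tag{4.5}$$
Put $\nu_y=\nu_+$ for $y\in W$, and $\nu_y=\nu_-$ otherwise. For $\eta\sim\mu$ and an independent uniform site $x$, we also obtain
$$(X,\ x/L-X,\ \tau_x\eta)\ \Longrightarrow\ dX\,dy\,\nu_y(d\eta).\tag{4.6}$$

## 5. Moving the contour

### 5.1 Partial shifts

For each good $\Gamma$, fix a counterclockwise Euler tour that does not cross itself. Its winding number is $1_V$.

Cut the tour into two arcs at two points, called *kinks*. Translate one arc by $\pm e_1$, and reconnect by a horizontal step at each kink. Let $V'$ be the set of sites with odd winding number for the new closed walk. We call $V'$ a *partial shift* of $V$. Moving a kink by one step changes $V'$ by at most one site.

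By (G3), for $\ell_0\le s\le\ell^2$ the two arcs come within distance $s$ of each other only within $2s+C_0$ steps of a kink. So by Lemma 3(d),
$$|\partial V'|\le|\Gamma|+2,\qquad\Xi_V\lesssim\Xi_{V'}.\tag{5.1}$$
We also have
$$\bar n_{V'}-\bar n_V=\pm\delta\cdot(\text{height gained along the translated arc})+O(\ell^C).\tag{5.2}$$

To prove (5.2), consider $P_{V'}(\eta_x)-\rho_--\delta\operatorname{wind}(x)$. This is bounded, and it is negligible at distance more than $4\ell$ from the walk. Away from the $O(\ell)$-neighbourhoods of the kinks, Lemma 3(a) shows that it is simply translated along with the arc. So its sum changes by $O(\ell^C)$. The sum of the winding numbers is $\oint x_1\,dx_2$, which changes by plus or minus the height gained.

Call a vertex $v$ of a contour *regular* if, for one of the functions $\varphi=x_1\pm x_2$, the edges of the contour in
$$B(v,3\ell_0)\cap\{|\varphi-\varphi(v)|\le3\}$$
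form a single six-edge path on which $\varphi$ is monotone.

Every arc of $\ell$ steps of a good contour contains at least $\ell/2$ regular vertices. Indeed, by (G2), one of the functions $\pm x_1\pm x_2$ increases by at least $0.99\ell$ along the arc. It therefore decreases on at most $0.005\ell$ steps, and at most that many unit intervals of levels are crossed more than once. By (G3), the rest of the tour affects only $O(\ell_0)$ vertices at the ends of the arc.

Suppose the two kinks are regular and far apart. Then $\partial V'$ is again a single contour. The two edges at each kink are replaced by a path of one or three edges, and no other contact is created or destroyed. To see this, note that by (G3) contacts can occur only within $\ell_0$ steps of a kink, where the levels of $\varphi$ separate the two arcs.

### 5.2 A random schedule

Put $M=\lceil L^{0.23}\rceil$ and $H=L/M\asymp L^{0.77}$. Fix a site $\mathbf c$, and let $\mathcal G_{\mathbf c}$ be the set of good $\Gamma$ with $|\mathbf c(\Gamma)-\mathbf c|\le K$. For $k\in\mathbb Z/2M\mathbb Z$, let $\mathbf p_k$ be the point of $\mathbf c+L\,\partial W$ at angle $\pi k/M$ counterclockwise from the downward direction. Thus $\mathbf p_k$ and $\mathbf p_{-k}$ have equal heights.

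Given $\Gamma\in\mathcal G_{\mathbf c}$, choose regular vertices $v_k$ independently, with probabilities proportional to
$$\big(1-|v-\mathbf p_k|/10K\big)_+.$$
Each normalizing sum is of order $K$.

By (G3), $v_k$ and $v_{k+1}$ are joined by an arc of $O(H)$ steps. Two consecutive such arcs cannot be nested. Otherwise the tour would return to within $O(K)$ of $v_k$ after a number of steps of order $H$, contradicting (G3). Since these arcs together wind once around $\mathbf c$, they partition the tour.

Start with both kinks at $v_0$, and translate the lower arc by $e_1$. For $k=0,\dots,M-1$, move the right kink from $v_k$ to $v_{k+1}$, and then the left kink from $v_{-k}$ to $v_{-k-1}$. This gives sets
$$V=V_0,\ V_1,\ \dots,\ V_T=V+e_1,\qquad T=|\Gamma|.$$
By (5.2), all of them are neighbours of $V$, if we take as layer the $2\ell^2$-neighbourhood of $\Gamma$.

Let $t_k$ be the time at which the kinks are at $v_{\pm k}$. Define
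$$\varpi_{\mathbf c,k}(\Gamma')=\sum_{\Gamma\in\mathcal G_{\mathbf c}}\mu[\Gamma]\,P(\partial V_{t_k}=\Gamma'\mid\Gamma).$$
Let $\mathcal G_{\mathbf c}^+$ be the set of long contours that fit in a square of side $0.9L$, have admissible interior, and satisfy $|\mathbf c(\Gamma)-\mathbf c|\le K+4$. It supports $\varpi_{\mathbf c,k}$. By translation invariance and Lemma 6,
$$\mu[\mathcal G_{\mathbf c}^+]=(1+o(1))\,\mu[\mathcal G_{\mathbf c}]\asymp K^2/L^2.\tag{5.3}$$

**Lemma 7.** *Uniformly in $\mathbf c$ and $0\le k<M$,*
$$\sum_{\Gamma'\in\mathcal G_{\mathbf c}^+}\frac{\big(\varpi_{\mathbf c,k}(\Gamma')-\mu[\Gamma']1_{\mathcal G_{\mathbf c}}(\Gamma')\big)^2}{\mu[\Gamma']}=o(K^2/L^2).$$

The proof counts two insertions at once, in the spirit of Kesten's ratio argument for self-avoiding walks [Ke].

*Proof.* The case $k=0$ is trivial. The total mass of $\varpi=\varpi_{\mathbf c,k}$ is $\mu[\mathcal G_{\mathbf c}]$. So by (5.3) it suffices to show that
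$$\sum_{\Gamma'}\varpi(\Gamma')^2/\mu[\Gamma']\le(1+o(1))\,\mu[\mathcal G_{\mathbf c}^+].$$
The left side is a sum over pairs of triples $(\Gamma,v,v')$ and $(\tilde\Gamma,\tilde v,\tilde v')$ with the same partial shift $\Gamma'$. Each term is $\mu[\Gamma]\mu[\tilde\Gamma]/\mu[\Gamma']$ times the selection probabilities of the four vertices.

Suppose first that $|v-\tilde v|\le\ell$ or $|v'-\tilde v'|\le\ell$. Given the first triple, there are $\lesssim K$ choices of the second, each with selection probability $O(K^{-2})$. Also $\mu[\tilde\Gamma]\lesssim\mu[\Gamma']$, by (5.1) and Lemma 5(b). These pairs contribute $\lesssim\mu[\mathcal G_{\mathbf c}]/K$.

For the remaining pairs, the four modifications of the contour take place far apart. Undo all four in $\Gamma'$, and call the result $\Gamma^0$. Up to translation, we have the following local identities.

* Near $v$ and $v'$, the contour $\Gamma^0$ agrees with $\Gamma$, and $\tilde\Gamma$ agrees with $\Gamma'$.
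* Near $\tilde v$ and $\tilde v'$, the contour $\Gamma^0$ agrees with $\tilde\Gamma$, and $\Gamma$ agrees with $\Gamma'$.
* Elsewhere, by (G3), all four agree on neighbourhoods of radius $3\ell_0$.

Hence $\Gamma^0\in\mathcal G_{\mathbf c}^+$, and by Lemma 3(d) the products of the factors $z^{|\Gamma|}\Xi_V$ over $(\Gamma,\tilde\Gamma)$ and over $(\Gamma^0,\Gamma')$ agree up to $1+o(1)$.

Moreover, $\Gamma^0$ is a partial shift of $\Gamma$ by $-e_1$, and $\Gamma'$ is a partial shift of $\tilde\Gamma$ by $e_1$. In both cases the kink heights differ by $O(K)$. So (5.2) and Lemma 5(b) give
$$\mu[\Gamma]\mu[\tilde\Gamma]/\mu[\Gamma']=(1+o(1))\,\mu[\Gamma^0].$$

The contour $\Gamma^0$, with its four marked regular vertices, determines both triples. In passing from $\Gamma$ or $\tilde\Gamma$ to $\Gamma^0$, each selection weight changes by $O(1/K)$, and each normalizing sum changes by $O(\ell)$. So for fixed $\Gamma^0$, the products of selection probabilities sum to at most $1+o(1)$. Summing over $\Gamma^0$ finishes the proof. ∎

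## 6. The force balance

In this section $f=f_L$ satisfies $|f|\le1$ and $\mathcal E(f)\le CL^{-4}$. By Lemma 4, (4.4) and Cauchy–Schwarz, every function $\Psi(\zeta,x)$ satisfies
$$L\,\mu^\circ\Big[\sum_x|\Psi\,\nabla_iu(x)|\Big]\le C\Big(L^{-2}\mu^\circ\Big[\sum_x\Psi^2\kappa(x)^{10}\Big]\Big)^{1/2}.\tag{6.1}$$

**Proposition 8.** *For smooth $\phi$ on $\mathbb T^2$ and $i=1,2$,*
$$-\mu\big(f\,\partial_i\phi(X)\big)=\delta L\,\mu^\circ\Big[\phi(X)\sum_x1_W(x/L-X)\,\nabla_iu_\zeta(x)\Big]+o(1).$$

*Proof.* By symmetry take $i=1$. Choose a good $\Gamma$ with weight $\mu[\Gamma]$, a uniform site $\mathbf c\in B(\mathbf c(\Gamma),K)$, and the schedule of §5.2. Let $A$ be the $2\ell^2$-neighbourhood of $\Gamma$. Sample $\vartheta$ from $\mu_V$, discarding bad values. Write $\mathbb E$ for the sum over all these choices, and put $P_t=P_{V_t}^\vartheta$.

*Step 1: averaging over the reservoir.* Let $\xi$ be any configuration with the values outside $A$ prescribed by $\vartheta$. Put $n=N-|\xi|$ particles uniformly in $R$. Let $\hat f(\xi)$ be the resulting mean of $f$. For a ball $B$ of radius $r$, set
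$$m_B(\xi)=\operatorname*{avg}_{y\in R\cap B}\big(E[f\mid y\text{ occupied}]-E[f\mid y\text{ vacant}]\big).$$

Let $\varsigma$ be a uniform $(n-1)$-subset of $R$, let $Y$ be uniform in $R\setminus\varsigma$, and put $\zeta=\xi\cup\varsigma$ and $u=u_\zeta$. The variables
$$\Theta_1=\operatorname*{avg}_{y\in R\cap B}\frac{1\{y\in\varsigma\}}{(n-1)/|R|},\qquad\Theta_0=\operatorname*{avg}_{y\in R\cap B}\frac{1\{y\notin\varsigma\cup Y\}}{1-n/|R|}$$
are bounded, with mean one and variance $O(r^{-2})$. For $v\in A\setminus\xi$, exchangeability gives the exact identities
$$\hat f(\xi\cup v)-\hat f(\xi)=E[u(v)-u(Y)],\tag{6.2}$$
$$m_B(\xi)=\operatorname*{avg}_{y\in R\cap B}E[u(y)-u(Y)\mid y\notin\varsigma\cup Y],$$
$$m_B(\xi\cup v)-m_B(\xi)=E[(\Theta_1-\Theta_0)(u(v)-u(Y))].$$

With $L^2$ norms taken over $\varsigma$, define
$$\operatorname{err}_x(\xi)=\|\operatorname{osc}_{B(x,2r)}u\|_2+L^{-0.01}\|\operatorname{osc}_{\mathbb T_L}u\|_2.$$
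The identities imply
$$m_B(\xi)=E[u(y)-u(Y)]+O(\operatorname{err}_x(\xi))\qquad\text{if }y\in B\subset B(x,2r),\tag{6.3}$$
$$|m_B(\xi\cup v)-m_B(\xi)|\le C\operatorname{err}_x(\xi)/H,\tag{6.4}$$
$$|m_B(\xi)|+|\hat f(\xi\cup v)-\hat f(\xi)|\le CL^{0.01}\operatorname{err}_x(\xi).\tag{6.5}$$

*Step 2: the total error.* Let $\mathcal U_x$ be the family of initial lexicographic segments of sets $\operatorname{Int}\gamma$. Here $\gamma$ ranges over the even subsets of connected sets of at most $\ell_0$ edges in $B(x,3\ell)$. Then $|\mathcal U_x|\lesssim1$. Put
$$\varepsilon_{t,x}=\sum_{U\in\mathcal U_x,\ U\subset A}P_t\big[\operatorname{err}_x(\xi\triangle U);\ \xi\text{ typical},\ w(\xi\triangle U)\ge w(\xi)\big].$$
This controls the errors along every erasing path near $x$ that starts from a sample of $P_t$.

Let $x_t$ be a site adjacent to the kink that moves between times $t$ and $t+1$. Let $\mathcal I$ be the list of the following pairs:

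1. $(t,x_t)$ and $(t+1,x_t)$, for $0\le t<T$;
2. $(t_k,x)$, for $0\le k<M$ and $x\in A$ within distance $H$ of $\mathbf p_k$ or $\mathbf p_{-k}$;
3. $(0,x)$ and $(T,x)$, for $x\in A$.

We claim that
$$\mathbb E\sum_{(t,x)\in\mathcal I}\varepsilon_{t,x}\lesssim L^{-1.01}.\tag{6.6}$$

We bound the total weight with which a given pair $(\zeta,x)$ occurs, where $\zeta=(\xi\triangle U)\cup\varsigma$. Fix $\Gamma$, the two kinks and $U$. The weight of $\zeta$, including the factor $\mu[\Gamma]$, is then $\lesssim w(\zeta)/Z$. This follows from the computation (4.3), with $\mathsf b(|\xi\triangle U|+1)$ in the denominator, together with (5.1) and $w(\xi\triangle U)\ge w(\xi)$.

Next, $\zeta$, $U$ and the positions of the kinks determine $\Gamma$ up to $\lesssim1$ choices. Indeed, specify the $3\ell_0$ steps of the tour on either side of each kink, and subtract the corresponding parts of the shifted walk from $\partial(\zeta\triangle U)$ mod 2. The remaining arcs of the walk are connected components of the result, and their endpoints are known.

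It remains to count kink positions. All but $O(\ell)$ edges of $\Gamma$ reappear in $\partial\zeta$, in boundedly many arcs, each possibly translated by $e_1$. At distance more than $3\ell^2$ from $\Gamma$, the set $\partial\zeta$ consists of short contours. So any two contours that can produce $\zeta$ are within Hausdorff distance $O(\ell^2)$. Thus $\zeta$ determines $\mathbf c$ up to $O(K)$. It also determines a set $A(\zeta)$ that contains all possible $x$ and kinks, and has $\lesssim s$ points in each ball of radius $s$.

For pairs of types 1 and 2, the site $x$ then determines the index $k$ up to $O(1)$. Each kink located at one of the $v_j$ has $\lesssim K$ possible positions, each selected with probability $O(1/K)$. The moving kink in type 1 is next to $x$. Type 3 has no kinks. Hence the total weight of $(\zeta,x)$ is
$$\lesssim1_{x\in A(\zeta)}\,w(\zeta)/Z.$$

By Lemma 5(b,e), we may discard the $\zeta$ with $\max\kappa_\zeta>\ell^2$. Then (2.1) and Lemma 4 bound the sum in (6.6), with $\operatorname{err}^2$ in place of $\operatorname{err}$, by
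$$\lesssim(r+L^{0.98})\,\mathcal E(f)\lesssim L^{-3.98}\cdot L^{0.96}=L^{-3.02}.$$
The total mass is $\lesssim L$. Cauchy–Schwarz gives (6.6).

*Step 3: following the schedule.* Consider the step from $t$ to $t+1$, with $t_k\le t<t_{k+1}$. Put $B_{\pm k}=B(\mathbf p_{\pm k},r)$. Let $B=B_k$ if the right kink moves, and $B=B_{-k}$ otherwise.

If $V_{t+1}\ne V_t$, the two sets differ at one site. Take independent near gases $S$ and $S'$ for $P_t$ and $P_{t+1}$. Let $\xi$ be built from $V_t$ and $S$. Let $\xi'$ be built from $V_{t+1}$, using $S'$ on the clusters that touch the unit square of that site and $S$ elsewhere. By swapping, $\xi'$ has law $P_{t+1}$.

We pass from $\xi$ to $\xi'$ by erasing $S$ on these clusters, flipping the site, and reversing the erasure of $S'$. Put $q=|\xi'|-|\xi|$. Outside a negligible event, the clusters and the square together have at most $\ell_0$ edges, and $|q|\le\ell^C$; on that negligible event set $q=0$. By (6.2)–(6.4),
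$$\big|P_{t+1}\hat f-P_t\hat f-E[q\,m_B(\xi)]\big|+H\,|P_{t+1}m_{B_{\pm k}}-P_tm_{B_{\pm k}}|\lesssim\varepsilon_{t,x_t}+\varepsilon_{t+1,x_t}.\tag{6.7}$$

To factor the expectation, take a third independent gas $\tilde S$ for $P_t$. Swap the clusters of $S\cup\tilde S$ through the vertices of $B(x_t,2\ell)$, one vertex after another. Every intermediate configuration has law $P_t$, and consecutive ones are joined by two erasing paths. The variable $q$ depends only on $S'$ and on the contours of $S$ meeting this ball. So the last configuration is independent of $q$. By (6.4),
$$\big|E[q\,m_B(\xi)]-Eq\cdot P_tm_B\big|\lesssim\varepsilon_{t,x_t}.$$

There are $O(H)$ steps between $t_k$ and $t_{k+1}$. So (6.7) allows us to replace $P_tm_B$ by $P_{t_k}m_B$.

Let $J_k$ be the set of rows with heights from that of $\mathbf p_k$ to that of $\mathbf p_{k+1}$, with endpoints assigned so that the $J_k$ partition the rows of $\mathbf c+LW$. By (4.1) and (5.2), the numbers $Eq$ sum to $\delta|J_k|+O(K)$ while the right kink moves, and to $-\delta|J_k|+O(K)$ while the left kink moves. Since $KL^{0.01}\le CH$, the terms $O(K)$ are controlled by (6.5) and the pairs of type 2.

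Finally, put
$$Y_{\mathbf c,k}(\zeta)=\sum_{x\in\mathbf c+LW,\ x_2\in J_k}\nabla_1u_\zeta(x).$$
Each row of this sum telescopes to a difference between a value of $u$ in $B_k$ and one in $B_{-k}$. By (6.3) and the pairs of type 2, we may replace $|J_k|(m_{B_k}-m_{B_{-k}})$ by $E\,Y_{\mathbf c,k}$. Summing over $t$ and using (6.6), we get
$$\mathbb E\big[\phi(\mathbf c/L)(P_T\hat f-P_0\hat f)\big]=\delta\,\mathbb E\Big[\phi(\mathbf c/L)\sum_kQ_{V,V_{t_k}}(Y_{\mathbf c,k})\Big]+o(1/L).\tag{6.8}$$

*Step 4: the left side of (6.8).* Swap two independent samples of $P_0$, one vertex after another, over the whole layer. By (6.5),
$$P_0|\hat f-P_0\hat f|\lesssim L^{0.01}\sum_{x\in A}\varepsilon_{0,x}.$$
By Lemma 5(d),
$$|\mu_V(f\mid\vartheta)-P_0\hat f|\le CL^{-0.28}P_0|\hat f-P_0\hat f|.$$
The same bounds hold at time $T$. By Lemma 5(c), changing the law of $\vartheta$ from $\mu_V$ to $\mu_{V+e_1}$ costs $O(L^{-1.1})$. So up to $o(1/L)$, the left side of (6.8) is
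$$\mathbb E\big[\phi(\mathbf c/L)(\mu_{V+e_1}f-\mu_Vf)\big]=\mathbb E\big[\big(\phi((\mathbf c-e_1)/L)-\phi(\mathbf c/L)\big)\,\mu_Vf\big].$$
The equality is translation invariance. By (4.5) and Lemma 6, this is $-L^{-1}\mu(f\,\partial_1\phi(X))+o(1/L)$.

*Step 5: the right side of (6.8).* We replace $Q_{V,V_{t_k}}$ by $\mu'_{V_{t_k}}$ using Lemma 5(b), and then by $\mu_V'$ using Lemma 7. Writing $V'=\operatorname{Int}\Gamma'$, the total error is at most
$$CK^{-2}\sum_{\mathbf c,k}\sum_{\Gamma'\in\mathcal G_{\mathbf c}^+}\alpha_{\mathbf c,k}(\Gamma')\,\mu'_{V'}|Y_{\mathbf c,k}|,\qquad\text{where}\quad\sum_{\Gamma'}\frac{\alpha_{\mathbf c,k}(\Gamma')^2}{\mu[\Gamma']}=o(K^2/L^2).$$
By Lemma 5(e),
$$\big(\mu'_{V'}|Y_{\mathbf c,k}|\big)^2\le CL|J_k|\ \mu'_{V'}\Big[\sum_{x:\,x_2\in J_k}\mathfrak e(x)\Big].$$
We have $\sum_k|J_k|\le L$, and each $\Gamma'$ lies in $O(K^2)$ of the sets $\mathcal G_{\mathbf c}^+$. So Cauchy–Schwarz, (4.4) and Lemma 4 bound the error by $o(L)\,\mathcal E(f)^{1/2}=o(1/L)$.

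Finally, (4.5), (6.1) and Lemma 5(e) allow us to replace $\mathbf c/L$ by $X(\zeta)$. Multiplying by $L$ proves the proposition. ∎

## 7. Proof of Theorem 1

Let $\Pi$ be the orthogonal projection of $L^2(\mathbb T^2;\mathbb R^2)$ onto gradients. By Parseval's identity and the square symmetry of $W$,
$$\langle\Pi(e_i1_W),\Pi(e_j1_W)\rangle=\sum_{k\ne0}\frac{k_ik_j}{|k|^2}\,|\widehat{1_W}(k)|^2=\tfrac12\lambda(1-\lambda)\,1_{i=j}.\tag{7.1}$$
Note that $\mathsf D=2\sigma/(\delta^2\lambda(1-\lambda))$.

**Lemma 9.** *Suppose that $|f_L|\le1$, $L^4\mathcal E(f_L)\le C$, and $\mu(f_L\phi(X))\to\int\bar f\phi$ for all continuous $\phi$. Then $\bar f\in H^1(\mathbb T^2)$ and*
$$\liminf_LL^4\mathcal E(f_L)\ge\mathsf D\int|\nabla\bar f|^2.$$

*Proof.* We take a two-scale limit, as in [Ng]. The functions $L^3\nabla_{x,x+e_i}f_L$ are bounded in $L^2$ when $\eta\sim\mu$ and $x$ is uniform. By (4.6), along a subsequence realizing the lower limit there are forms $\omega^{X,y}$ such that
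$$L\sum_x\mu\big[\Psi(X,x/L-X)\,\tau_xg\ \nabla_{x,x+e_i}f_L\big]\to\iint\Psi(X,y)\,\nu_y(g\,\omega_i^{X,y})\,dX\,dy$$
for all continuous $\Psi$ and local $g$. By lower semicontinuity, $\iint\|\omega^{X,y}\|^2\le\liminf L^4\mathcal E(f_L)$.

Changing a fixed local pattern multiplies $w$ by the same constant as it multiplies $\nu_\pm$. With probability tending to one it changes $X$ by $o(1)$. So such changes commute with the limit. In particular, $\omega^{X,y}$ is closed for almost every $(X,y)$. Let $a(X,y)$ be its slope. We claim that
$$L\,\mu^\circ\Big[\sum_x\Psi(X,x/L-X)\,\nabla_iu(x)\Big]\to\iint\Psi\,a_i.\tag{7.2}$$

By (6.1) and Lemma 5(e), we may first restrict to $\kappa(x)\le k_0$ and let $k_0\to\infty$ afterwards. On each such local pattern, the path in Lemma 4 writes $\nabla_iu_\zeta(x)$ as a fixed finite sum of gradients $\nabla_bf_L$, evaluated at local modifications of $\zeta$. Change variables to these modifications, using (4.4). The restriction to the support of $\mu^\circ$ has vanishing effect: by Theorem A and Lemma 6, a bounded modification far from $\Gamma$ typically leaves all other contours short. The same change of variables under $\nu_y$ identifies the limit, and proves (7.2).

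A smooth divergence-free field on $\mathbb T^2$ is within $O(1/L)$ of a lattice field of zero discrete divergence. Such a lattice field is orthogonal to $\nabla u$. So (7.2) shows that $a(X,\cdot)$ is a gradient for almost every $X$.

By (6.1), the convergence (7.2) extends to $\Psi=\phi(X)1_W(y)$. Proposition 8 now gives, in the sense of distributions,
$$\nabla\bar f(X)=\delta\int_Wa(X,y)\,dy.$$
By (7.1) and Bessel's inequality, $|\nabla\bar f|^2\le\frac12\delta^2\lambda(1-\lambda)\int|a|^2dy$. Together with (3.1), this proves the lemma. ∎

**Lemma 10.** *For smooth $\phi$ and $\varepsilon>0$, there are functions $F_L$ with $F_L-\phi(X)\to0$ in $L^2(\mu)$ and*
$$\limsup_LL^4\mathcal E(F_L)\le\mathsf D\int|\nabla\phi|^2+\varepsilon.$$

*Proof.* Take a symmetric Fourier truncation of $\Pi(e_j1_W)$ and normalize it. By (7.1), this gives smooth functions $\psi_1,\psi_2$ with
$$\int\varrho\,\psi_j=0,\qquad\int\varrho\,\partial_i\psi_j=1_{i=j},$$
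and with $\sigma\int\nabla\psi_i\cdot\nabla\psi_j$ as close as we like to $\mathsf D\,1_{i=j}$. Put $a(X,y)=\sum_j\partial_j\phi(X)\nabla\psi_j(y)$.

Choose local functions $g_i^\pm$ that nearly minimize $\|j^{e_i}+dg\|$ in the two phases. Then choose smooth $\chi_\pm$ with values in $[0,1]$, close in $L^2$ to $1_W$ and $1_{W^c}$. With $y_x=x/L-X$, set
$$F_L=\phi(X)+L^{-2}\sum_{x\in\eta}\sum_j\partial_j\phi(X)\,\psi_j(y_x)+L^{-3}\sum_{x,i,\pm}\chi_\pm(y_x)\,a_i(X,y_x)\,\tau_xg_i^\pm.$$
Multiply this by a smooth cutoff in the two Fourier coefficients of $\pi$ that define $X$. Take the cutoff to vanish when either is small, and to equal one near their typical moduli.

On the support of the cutoff, an exchange changes $X$ by $O(L^{-3})$. So $L^3\nabla_bF_L$ is uniformly bounded. By (4.5) and the normalization of $\psi_j$, both $F_L-\phi(X)$ and the partial derivative of $F_L$ with respect to $X$ tend to zero in probability. Hence, in probability,
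$$L^3\nabla_{x,x+e_k}F_L=\tau_x\Big(j^a+\sum_{i,\pm}\chi_\pm a_i\,dg_i^\pm\Big)_k+o(1),$$
with the coefficients evaluated at $(X,y_x)$. By (4.6), $L^4\mathcal E(F_L)$ converges to a number as close as we like to $\sigma\iint|a|^2$. ∎

**Finite-dimensional distributions.** Let $\phi(X)=\cos(2\pi k\cdot X+\alpha)$, and put $\gamma=4\pi^2\mathsf D|k|^2$ and $f_L=(1-L^4\mathcal L)^{-1}\phi(X)$. Then $|f_L|\le1$ and $L^4\mathcal E(f_L)\le1$. The function $f_L$ minimizes
$$\mathcal J_L(f)=L^4\mathcal E(f)+\mu(f^2)-2\mu(f\phi(X)),$$
and $\mathcal J_L(F)-\mathcal J_L(f_L)\ge\mu((F-f_L)^2)$ for every $F$.

By Lemma 9 applied along subsequences, $\liminf\mathcal J_L(f_L)$ is at least the minimum of $\int(\mathsf D|\nabla g|^2+g^2-2g\phi)$. This minimum is attained at $g=\phi/(1+\gamma)$. Lemma 10 applied to this $g$ then gives
$$f_L-\phi(X)/(1+\gamma)\to0\quad\text{in }L^2(\mu).$$
So the spectral measure of $\phi(X)$ for $-L^4\mathcal L$ concentrates at $\gamma$. Therefore
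$$e^{tL^4\mathcal L}\phi(X)-(e^{t\mathsf D\Delta}\phi)(X)\to0\quad\text{in }L^2(\mu).$$
This extends to all continuous $\phi$. The Markov property gives convergence of the finite-dimensional distributions of $X$, for initial laws of bounded density.

**Tightness.** It suffices to start from $\mu$. For smooth $\psi$, the process $Y_t=\int\psi\,d\pi(\eta(L^4t))$ has jumps of size $O(L^{-3})$ at total rate $O(L^6)$. By reversibility we have the forward–backward decomposition of [LZ],
$$Y_t-Y_0=\tfrac12M_t-\tfrac12(M_T^*-M_{T-t}^*),\qquad0\le t\le T,$$
where $M$ and $M^*$ are the Dynkin martingales of the process and of its time reversal. Their predictable quadratic variations grow at bounded rate, and their jumps vanish. So $\pi(\eta(L^4\cdot))$ is tight, with continuous limits.

By (4.5), every limit lies at all rational times in the compact set of translates of $\varrho(y)\,dy$. By continuity it lies there at all times. Since $X$ is a continuous function of $\pi$ near this set, the joint convergence follows.

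**Asymptotics of $\sigma$.** Taking $g=0$ gives $\sigma\le\rho_-=(1+o(1))z^4$ as $\beta\to\infty$.

For the lower bound, call a bond *open* if there is no particle within distance one of its ends. Keeping only the jumps of an isolated particle across open bonds, we get for any local $g$
$$\|j^{e_1}+dg\|^2\ge z^4\sum_i\nu_-\big[1_{\{0,e_i\}\text{ open}}\,(1_{i=1}+\tau_{e_i}\psi-\psi)^2\big],$$
where $\psi(\zeta)=\sum_x(\tau_xg(\zeta\cup0)-\tau_xg(\zeta))$ is local.

Assign to each dual vertex the maximal height in its connected component of duals of non-open bonds. The increments of this function define a stationary divergence-free flow, supported on open bonds, with mean $e_1$. A nontrivial component of diameter $s$ requires a chain of contours, at bounded successive distances, of total length at least $\max(4,s/C_0)$. So by the Peierls bound, the mean energy of the flow tends to one as $\beta\to\infty$.

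The mean pairing of this flow with $(1_{i=1}+\tau_{e_i}\psi-\psi)_i$ equals one. Cauchy–Schwarz gives $\sigma\ge(1-o(1))z^4$. Since $z^4=e^{-2\beta}$, Theorem 1 is proved. ∎
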